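\documentclass[10pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aut}{\textnormal{Aut}}
\newcommand{\Gal}{\textnormal{Gal}}
\newcommand{\SL}{\textnormal{SL}}
\newcommand{\GL}{\textnormal{GL}}
\newcommand{\Cl}{\textnormal{Cl}}
\newcommand{\Sel}{\textnormal{Sel}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Cohen-Lenstra Moments for Central Extensions and for $S_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Wood's conjecture predicts, from the conjugacy classes of involutions in the Galois group over $\Q$, whether the average number of unramified $G$-extensions of a quadratic field is finite. We prove new cases on both sides of this dichotomy. The average is bounded for $G=\SL_2(\F_3)$, and for $G=\SL_2(\F_5)$ when the group over $\Q$ is a double cover of $S_5$. Both follow from a general theorem, which passes the predicted upper bound from a group with a positive level of distribution to its central extensions. For $G=S_4$, where Bhargava showed that the average is infinite, we find the exact asymptotic: the average over discriminants up to $X$ is asymptotic to an explicit multiple of $(\log X)^2$.
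\end{abstract}

\section{Introduction}

This paper concerns nonabelian versions of the Cohen-Lenstra moments [CL]. Let $G$ have index $2$ in a finite group $G'$. Write $N^\pm(G,G';X)$ for the number of pairs $(k,L)$ such that $k$ is a quadratic field with $0<\pm d_k\le X$, the extension $L/k$ is unramified at every place, and $L$ is Galois over $\Q$ with
\begin{align*}
(\Gal(L/k),\Gal(L/\Q))\cong(G,G').
\end{align*}
Write $N^\pm(G;X)$ for the sum over the finitely many possible pairs $(G,G')$. There are $\sim 3X/\pi^2$ quadratic fields of each sign, so the moments studied by Bhargava [Bh], Alberts [A] and Wood [W] are
\begin{align*}
E^\pm(G,G')=\lim_{X\to\infty}\frac{N^\pm(G,G';X)}{3X/\pi^2}.
\end{align*}

Call an element of order $2$ in $G'-G$ an \emph{outside involution}, and suppose that these elements generate $G'$. Let $\nu$ be the number of conjugacy classes they form. Wood conjectures that $E^\pm(G,G')$ is finite when $\nu=1$ and infinite when $\nu>1$. The Malle-Bhargava principle suggests the more precise order of growth
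\begin{align}\label{prediction}
N^\pm(G,G';X)\asymp X(\log X)^{\nu-1}.
\end{align}

To our knowledge, the literature proves finiteness over $\Q$ for three nontrivial pairs. These are $(C_3,S_3)$, by Davenport and Heilbronn [DH], and $(A_4,S_4)$ and $(A_5,S_5)$, by Bhargava [Bh]. On the infinite side, Bhargava treated $(S_n,S_n\times C_2)$ for $n\le5$, and Alberts treated the nonabelian groups of order $8$. Asymptotics for certain $2$-groups followed in [AK] and [Kl]. For cyclic groups of order $3\cdot2^j$ see [KPS] and [KLST]. Over $\F_q(t)$ with $q$ large, much more is known [LL].

In Section 2 we record the group theory we need. In Section 3 we prove the upper bound in \eqref{prediction} for central extensions of a group whose fields can be counted with local conditions and a power saving.

In Section 4 we apply this to $S_4$ and $S_5$, and obtain unconditionally
\begin{align*}
N^\pm(\SL_2(\F_3);X)\ll X,\qquad N^\pm(\SL_2(\F_5),2.S_5;X)\ll X.
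\end{align*}
Thus two more nonabelian groups have bounded moments. We also show that only $O(X/\sqrt{\log X})$ quadratic fields have such an extension at all.

In Section 5 we turn to $G=S_4$, where $\nu=3$. Composing quartic fields of squarefree discriminant with quadratic fields, as in [Bh], produces about $X\log X$ unramified extensions. We show that these are a negligible part of the total:
\begin{align*}
N^+(S_4;X)\sim\frac{\cP}{192}X(\log X)^2,\qquad N^-(S_4;X)\sim\frac{5\cP}{96}X(\log X)^2,
\end{align*}
where $\cP=\prod_p(1+3/p)(1-1/p)^3$.

These results fall short of Wood's conjecture in general. Even for $\SL_2(\F_3)$ and $\SL_2(\F_5)$ we prove only that the averages are bounded. We do not prove that they converge, or that they stay away from zero.

\section{GI-extensions}

Following Boston and [A], we call $G'$ a \emph{GI-extension} of $G$ if its outside involutions generate it. A \emph{prime discriminant} $p^*$ is $(-1)^{(p-1)/2}p$ for odd $p$, or one of $-4,8,-8$ for $p=2$. We write $\chi_d$ for the character of $\Q(\sqrt d)$, and we fix an inertia group $I_p\le G_\Q$ for each prime $p$.

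\begin{lemma}\label{local}
Let $L/\Q$ have group $G'$, and let $k$ be the fixed field of $G$. Then $L/k$ is unramified above $p$ if and only if the image of $I_p$ is trivial or generated by an outside involution. In the second case this involution commutes with the decomposition group, and $I_p$ acts through $\chi_{p^*}$, where $p^*$ is the prime discriminant at $p$ in the factorization of $d_k$. If $L/k$ is unramified at every prime, then $G'$ is a GI-extension of $G$.
\end{lemma}

\begin{proof}
The extension is unramified above $p$ exactly when the inertia group injects into $G'/G$. It is then a normal subgroup of order at most $2$ in the decomposition group, and hence central there. Finally, $G'$ is generated by its inertia groups, by Minkowski's theorem.
\end{proof}

\begin{lemma}\label{binary}
Let $(q,n)$ be $(3,4)$ or $(5,5)$. Let $G'$ be a GI-extension of $G=\SL_2(\F_q)$, and let $Z=\{\pm1\}$. If $q=5$, assume that $G'/Z\cong S_5$.
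\begin{enumerate}
\item $Z$ is central in $G'$, and $G'/Z\cong S_n$.
\item The outside involutions are exactly the lifts of transpositions.
\item An element of $S_{n-2}$, acting on $\{3,\dots,n\}$, fixes both lifts of $(12)$ under conjugation if it is even, and exchanges them if it is odd. In particular $\nu=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $Z$ is normal of order $2$, so it is central. For $q=3$, the group $G'/Z$ contains $A_4$ with index $2$, so it is $S_4$ or $A_4\times C_2$. The latter has a quotient of order $3$ and is not generated by involutions. This proves (1).

For $n\le5$ every odd involution in $S_n$ is a transposition. So outside involutions lie over transpositions. Since one exists, conjugating it and multiplying by $Z$ gives (2).

The only involution in $G$ is $-1$, so the lifts of $(12)(34)$ have order $4$. Hence lifts of $(12)$ and $(34)$ do not commute. The action on the two lifts of $(12)$ is therefore a nontrivial homomorphism $S_{n-2}\to C_2$, which must be the sign.
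\end{proof}

Such extensions exist. For $q=3$ one has $\GL_2(\F_3)$. For $q=5$ one has the double cover $2.S_5$ in which transpositions lift to involutions.

\begin{lemma}\label{complete}
If $S_4$ has index $2$ in $G'$, then $G'=S_4\times C_2$. There are $10$ outside involutions, and $\nu=3$.
\end{lemma}

\begin{proof}
The group $S_4$ has trivial center and only inner automorphisms, so $G'$ is the direct product of $S_4$ and its centralizer. The outside involutions are the elements $(g,-1)$ with $g^2=1$.
\end{proof}

\section{Central extensions}

Let $G'$ be a GI-extension of $G$, let $Z\le G$ be central in $G'$, and put $\Gamma=G'/Z$. In this section we assume that the outside involutions of $G'$ all map into one conjugacy class of $\Gamma$. Fix $x$ in that class and put $C=C_\Gamma(x)/\langle x\rangle$.

A surjection $\phi:G_\Q\to\Gamma$ has a \emph{type} $t_p(\phi)$ at each prime $p$. The type is ``unramified'' if $\phi(I_p)=1$. If $\phi(I_p)$ is conjugate to $\langle x\rangle$, the type is the conjugacy class of $C$ determined by Frobenius. In all remaining cases the type is ``other''.

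\begin{definition}
We say that $(\Gamma,x)$ has a positive level of distribution if there are a set $\cF$ of surjections $G_\Q\to\Gamma$ and a positive integer $H(\phi)$ for each $\phi\in\cF$ with the following properties.
\begin{itemize}
\item[(a)] $H(\phi)$ is divisible by every prime ramified in $\phi$. Every surjection $\phi$ with no prime of type ``other'' lies in $\cF$ and has $H(\phi)=|d_k|$, where $k$ is the fixed field of $\phi^{-1}(G/Z)$.
\item[(b)] For all $p$ larger than some $p_0$ there is a probability measure $\mu_p$ on types such that $\mu_p(\textnormal{other})=O(p^{-2})$ and, for each conjugacy class $t$ of $C$,
\begin{align*}
\mu_p(t)=\frac{\#t}{p\,\#C}+O(p^{-2}).
\end{align*}
\item[(c)] There are constants $\kappa,A,\delta>0$ such that, for every squarefree $m$ with all prime factors above $p_0$ and every choice of types $(t_p)_{p\mid m}$,
\begin{align*}
\#\{\phi\in\cF:H(\phi)\le X,\ t_p(\phi)=t_p\text{ for }p\mid m\}=\kappa X\prod_{p\mid m}\mu_p(t_p)+O(m^AX^{1-\delta}).
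\end{align*}
\end{itemize}
\end{definition}

The next lemma uses the method of Erd\H{o}s and Shiu [Sh]. A general result of this kind is due to Chan, Koymans, Pagano and Sofos [CKPS]. Our weights depend on the type of a prime, and not only on its exponent in $H(\phi)$, so we give the proof.

\begin{lemma}\label{sieve}
Suppose $(\Gamma,x)$ has a positive level of distribution. Let $w\ge0$ be a class function on $C$ with mean value $\beta$, and set $w(\textnormal{unramified})=1$ and $w(\textnormal{other})=0$. Then
\begin{align*}
\sum_{\substack{\phi\in\cF\\H(\phi)\le X}}\ \prod_{p>p_0}w(t_p(\phi))\ll X(\log X)^{\beta-1}.
\end{align*}
\end{lemma}

\begin{proof}
Fix $a\ge1$ with $w\le a$. Dropping finitely many factors from the product costs only a constant. So we may enlarge $p_0$ and assume $\mu_p(\text{unramified})\ge1/2$. All primes in this proof exceed $p_0$. Choose $c\ge1$ so that
\begin{align*}
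\frac{1}{\mu_p(\text{unramified})}\sum_{t\subset C}w(t)\mu_p(t)\le g(p):=\frac\beta p+\frac c{p^2},
\end{align*}
and extend $g$ multiplicatively to squarefree integers.

Put $R=X^\eta$ with $\eta>0$ small and fixed. For squarefree $d\le R$ and $1<z\le R$, consider the $\phi\in\cF$ with $H(\phi)\le X$ that are ramified at every $p\mid d$ and unramified at every other $p\le z$. Let $T(d,z)$ be the sum of $\prod_{p\mid d}w(t_p(\phi))$ over these $\phi$.

Fix the types at the primes dividing $d$, and apply Selberg's upper bound sieve to the other primes up to $z$. By (b), each of them ramifies with density $1/p+O(p^{-2})$. By (c), the remainder terms total $O(R^{O(1)}X^{1-\delta})$. Now sum over the types. Since $g(d)\ge R^{-2}$, the remainder is absorbed once $\eta$ is small, and we obtain
\begin{align}\label{selberg}
T(d,z)\ll\frac{Xg(d)}{\log z}.
\end{align}

Given $\phi$, list its ramified primes in increasing order. Let $d$ be the longest initial product that is at most $R$. Let $P$ be the next prime in the list, with $P=\infty$ if there is none. Put $j=1$ if $P>R^{1/2}$, and otherwise define $j\ge2$ by
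\begin{align*}
R^{1/(j+1)}<P\le R^{1/j}.
\end{align*}
By (a), at most $(j+1)/\eta$ ramified primes do not divide $d$. So the $\phi$ with given $j$ and $d$ contribute at most
\begin{align*}
a^{(j+1)/\eta}\,T(d,R^{1/(j+1)})\ll(j+1)a^{(j+1)/\eta}\frac{Xg(d)}{\log X}.
\end{align*}

For $j=1$ we use $\sum_{d\le R}g(d)\ll(\log X)^\beta$. For $j\ge2$ we have $d>R/P\ge R^{1/2}$, and every prime factor of $d$ is at most $y=R^{1/j}$. Let $B>0$. For $p\le y$ we have $p^{B/\log y}\le1+e^B\log p/\log y$, so
\begin{align*}
\sum_dg(d)\le R^{-B/(2\log y)}\prod_{p\le y}\left(1+g(p)p^{B/\log y}\right)\ll_Be^{-Bj/2}(\log X)^\beta.
\end{align*}
The sum over $j$ converges once $e^{B/2}>a^{1/\eta}$.
\end{proof}

Let $\Omega$ be the set of involutions of $G'$ lying over $x$. The group $C_\Gamma(x)$ acts on $\Omega$ by conjugation. The preimage of $\langle x\rangle$ in $G'$ is abelian, so the action factors through $C$.

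\begin{theorem}\label{central}
Suppose $(\Gamma,x)$ has a positive level of distribution. Then
\begin{align*}
N^\pm(G,G';X)\ll X(\log X)^{\nu-1}.
\end{align*}
Let $\lambda$ be the proportion of elements of $C$ with no fixed point in $\Omega$. Then only $O(X(\log X)^{-\lambda})$ fields $k$ occur among the pairs counted by $N^\pm(G,G';X)$.
\end{theorem}

\begin{proof}
For $y\in C$ let $w(y)$ be the number of its fixed points in $\Omega$. Every conjugacy class of outside involutions meets $\Omega$ in exactly one $C$-orbit. By the orbit counting lemma, $w$ has mean value $\nu$.

A pair $(k,L)$ gives a surjection $\tilde\phi:G_\Q\to G'$. By Lemma \ref{local} and (a), its projection $\phi$ to $\Gamma$ lies in $\cF$ and has $H(\phi)=|d_k|$. We bound the number of $\tilde\phi$ over a given $\phi$.

If $\phi$ is unramified at $p$, then $\tilde\phi(I_p)\le Z\le G$, so $\tilde\phi$ is unramified at $p$. If $\phi$ is ramified at $p$, then $\phi$ and $\tilde\phi$ have the same kernel on $I_p$. Hence $\tilde\phi|_{I_p}$ is determined by one involution lying over the generator of $\phi(I_p)$. This involution commutes with Frobenius, so there are at most $w(t_p(\phi))$ choices for it.

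Two lifts of $\phi$ differ by a character $G_\Q\to Z$. If they agree on every $I_p$, this character is unramified at every prime, and so it is trivial. Thus $\phi$ has $O(\prod_{p>p_0}w(t_p(\phi)))$ lifts of the required kind, and Lemma \ref{sieve} gives the first bound.

For the second bound, apply Lemma \ref{sieve} to the indicator function of $w>0$, which has mean value $1-\lambda$.
\end{proof}

\section{Unramified Binary Tetrahedral and Icosahedral Extensions}

We need Bhargava's counts of quartic and quintic fields with a power saving that is uniform in the local conditions. The following form is found in [CK] and [SST].

\begin{proposition}\label{quintic}
Let $n=4$ or $5$. Let $\mu_p$ be the probability measure on \'etale $\Q_p$-algebras $E$ of degree $n$ that is proportional to $|\textnormal{Disc}(E)|_p/\#\Aut(E)$. There are $\kappa,A,\delta>0$ with the following property. Let $m$ be squarefree and prime to $30$, and prescribe a splitting type $t_p$, ramified or not, at each $p\mid m$. Then the number of degree $n$ fields $K$ with Galois group $S_n$, with $|d_K|\le X$, and with these splitting types is
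\begin{align*}
\kappa X\prod_{p\mid m}\mu_p(t_p)+O(m^AX^{1-\delta}).
\end{align*}
\end{proposition}

\begin{lemma}\label{level}
For $n=4,5$ the pair $(S_n,(12))$ has a positive level of distribution.
\end{lemma}

\begin{proof}
Let $\cF$ consist of all surjections $\phi:G_\Q\to S_n$, and let $H(\phi)=|d_K|$ for the corresponding degree $n$ field $K$. Each $K$ comes from $n!$ surjections.

Suppose every nontrivial inertia group is generated by a transposition. Then on each $I_p$ the permutation representation is the sum of $\chi_{d_k}$ and $n-1$ trivial characters. The conductor-discriminant formula gives $|d_K|=|d_k|$, which proves (a).

Here $C=S_{n-2}$. For $p>5$, type $t\subset C$ means that $K\otimes\Q_p$ is the product of a ramified quadratic field and the unramified algebra with Frobenius class $t$. This is a splitting type. There are two such algebras, each with $2\#C/\#t$ automorphisms, so their total weight is $\#t/(p\,\#C)$. The unramified algebras have total weight $1$, and the remaining algebras have total weight $O(p^{-2})$. So (b) and (c) follow from Proposition \ref{quintic}.
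\end{proof}

Theorem \ref{central} therefore holds unconditionally whenever $(G/Z,G'/Z)\cong(A_n,S_n)$ with $n=4$ or $5$. In particular we have the following.

\begin{theorem}
We have
\begin{align*}
N^\pm(\SL_2(\F_3);X)\ll X\qquad\text{and}\qquad N^\pm(\SL_2(\F_5),2.S_5;X)\ll X.
\end{align*}
In each case, only $O(X/\sqrt{\log X})$ quadratic fields with $|d_k|\le X$ have such an extension.
\end{theorem}

\begin{proof}
By Lemma \ref{local}, only GI-extensions contribute. Lemmas \ref{binary} and \ref{level} show that Theorem \ref{central} applies to them, with $\nu=1$ and $\lambda=1/2$.
\end{proof}

\noindent\textbf{Remark:} The weight at a prime $p$ dividing $d_K$ is $1+\epsilon_p(K)$, where $\epsilon_p(K)$ is the sign of Frobenius in $S_{n-2}$. This sign is the local obstruction to the embedding problem studied by Serre [Se]. To evaluate the moments one would need cancellation in $\prod_{p\mid d}\epsilon_p(K)$ for divisors $d$ of $d_K$ as large as $X^{1/2}$. Proposition \ref{quintic} reaches only a small power of $X$.

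\section{The trivial GI-extension of $S_4$}

\begin{theorem}\label{main}
Let $c^+=1/192$ and $c^-=10/192$. For every $\varepsilon>0$,
\begin{align*}
N^\pm(S_4;X)=c^\pm\cP\,X(\log X)^2+O_\varepsilon\left(X(\log X)^{1+\varepsilon}\right).
\end{align*}
\end{theorem}

The exponent agrees with \eqref{prediction}, and $c^-/c^+$ is the number of outside involutions.

We sort the extensions by their cubic subfield $K$. For fixed $K$, class field theory writes the generating series as a finite sum of Euler products, as in [CT] and [AO]. Fields $K$ of every size up to $X^{1-o(1)}$ contribute to the main term, so we need estimates that are very uniform in $K$. For all but a few $K$ these come from a zero density theorem, a device also used in [PTW].

Let $\mathcal K$ be the set of isomorphism classes of cubic fields with no totally ramified prime. These fields are not cyclic. Write $h_2(K)=\#\Cl(K)[2]$. We use three known results, taken from [Bh2], [BTT] and [TZ, Theorem 1.2] respectively.

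\begin{proposition}\label{inputs}\
\begin{itemize}
\item[(a)] We have $\sum_{K\in\mathcal K,\,|d_K|\le T}h_2(K)\ll T$.
\item[(b)] Let $m$ be squarefree. At each $p\mid m$, prescribe either that $p$ ramifies, and put $\mu_p=1/(p+1)$, or that $p$ is unramified with Frobenius class $t\subset S_3$, and put $\mu_p=\frac{\#t}{6}\cdot\frac{p}{p+1}$. The number of $K\in\mathcal K$ with $0<\pm d_K\le T$ satisfying these conditions is
\begin{align*}
\kappa^\pm T\prod_{p\mid m}\mu_p+O(m^AT^{1-\delta}),\qquad\kappa^+=\frac1{2\pi^2},\quad\kappa^-=\frac3{2\pi^2},
\end{align*}
for absolute constants $A,\delta>0$.
\item[(c)] Let $\pi$ range over the cuspidal automorphic representations of $\GL_n/\Q$ with central character of finite order and analytic conductor at most $Q$. For $Q,T\ge1$ and $0\le\sigma\le1$, the functions $L(s,\pi)$ together have $O_n((QT)^{10^7n^4(1-\sigma)})$ zeros with $\textnormal{Re}(s)>\sigma$ and $|\textnormal{Im}(s)|\le T$.
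\end{itemize}
\end{proposition}

\begin{definition}
Fix the sign $\pm$ and a field $K\in\mathcal K$. A Hecke character $\varphi$ of $K$ with $\varphi^2=1$ is admissible if it satisfies the following conditions.
\begin{itemize}
\item At primes above $p\mid d_K$, it is unramified.
\item For $p\nmid d_K$, either it is unramified above $p$, or there are a prime discriminant $p^*$ and a set $S$ of primes above $p$ with odd total degree, such that $\varphi$ agrees on local units with $\chi_{p^*}\circ N_{K_\fp/\Q_p}$ at each $\fp\in S$ and is unramified at the other primes above $p$.
\item For the sign $+$, the field $K$ is totally real and $\varphi$ is trivial at every real place. For the sign $-$, the number of real places where $\varphi$ is nontrivial is odd if $d_K>0$ and even if $d_K<0$.
\end{itemize}
We write $f(\varphi)$ for the product of the numbers $|p^*|$ that occur.
\end{definition}

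\begin{lemma}\label{param}
We have
\begin{align*}
N^\pm(S_4;X)=\sum_{K\in\mathcal K}\#\{\varphi\textnormal{ admissible}:|d_K|f(\varphi)\le X\}+O(X\log X).
\end{align*}
\end{lemma}

\begin{proof}
By Lemma \ref{complete}, each pair $(k,L)$ has $L=Mk$, where $M$ is the fixed field of the center of $\Gal(L/\Q)$. Thus the pairs $(k,L)$ correspond to the pairs $(k,M)$ in which $M/\Q$ is an $S_4$-extension, $k\not\subset M$, and $Mk/k$ is unramified. The field $M$ has one cubic subfield $K$ up to isomorphism, and $K\in\mathcal K$ by Lemma \ref{local}.

Fix $K$ and its surjection $G_\Q\to S_3$. The permutation module is $\F_2^3=V\oplus\F_2$, where $V$ consists of the vectors of even weight. Accordingly $\F_2^3\rtimes S_3=S_4\times C_2$. Shapiro's lemma identifies the characters $\varphi$ satisfying $\varphi^2=1$ with the classes
\begin{align*}
(\psi,\chi)\in H^1(\Q,\F_2^3)=H^1(\Q,V)\oplus H^1(\Q,\F_2).
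\end{align*}
Here $\chi$ is the restriction of $\varphi$ to the ideles of $\Q$.

The module $V$ is irreducible and $H^1(S_3,V)=0$. Moreover, every automorphism of $S_4$ that is trivial on the quotient $S_3$ is conjugation by an element of $V$. So the classes $\psi\ne0$ correspond bijectively to the $S_4$-extensions $M\supset K$. Let $k$ be the field of the character $\chi\chi_{d_K}$. Then the pairs $(k,M)$ with $k\not\subset M$ correspond to the $\varphi$ with $\psi\ne0$ and $\chi\ne1,\chi_{d_K}$.

An element $(v,g)\in\F_2^3\rtimes S_3$ acts nontrivially on $k$ when $v$ and $g$ have opposite parity. We now apply Lemma \ref{local}.

Suppose $p\nmid d_K$. The condition is that $I_p$ acts trivially, or acts by some $\chi_{p^*}$ along a Frobenius-invariant vector of odd weight. The support of such a vector is a set $S$ as in the definition.

Suppose $p\mid d_K$, with inertia mapping to $(12)$. The outside involutions over $(12)$ are the elements $(v,(12))$ with $v=(0,0,0)$ or $(1,1,0)$. They form one orbit under conjugation by $\F_2^3$. So the condition is that the class of $\varphi$ vanishes in $H^1(I_p,\F_2^3)$, which means that $\varphi$ is unramified above $p$.

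At infinity, the condition is that $Mk$ is totally real for the sign $+$, and that $\chi\chi_{d_K}$ is odd for the sign $-$. Hence $Mk/k$ is unramified with the correct sign exactly when $\varphi$ is admissible, and then $|d_k|=|d_K|f(\varphi)$.

It remains to bound the admissible $\varphi$ that give no pair $(k,M)$. The conductor of $\chi$ is $f(\varphi)$, which is prime to $d_K$. So $\chi\ne\chi_{d_K}$. If $\chi=1$, then $\varphi$ is unramified at every finite prime, and Proposition \ref{inputs}(a) bounds the total by $O(X)$. If $\psi=0$, then $\varphi$ is determined by $\chi$, and the total is $\ll\sum_{|d_K|\le X}X/|d_K|\ll X\log X$.
\end{proof}

Let $\Sel(K)\le K^\times/K^{\times2}$ be the group of classes with even valuation at every finite prime. It has order $2^rh_2(K)$, where $r$ is the number of infinite places of $K$. For $\alpha\in\Sel(K)$ let $\chi_\alpha$ be the character of $K(\sqrt\alpha)/K$. The norm $N\alpha$ is $\pm1$ modulo squares, and we identify it with this sign.

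\begin{lemma}\label{series}
We have
\begin{align*}
\sum_{\varphi\textnormal{ admissible}}f(\varphi)^{-s}=\sum_{\alpha\in\Sel(K)}\gamma^\pm(K,\alpha)D_{K,\alpha}(s),\qquad|\gamma^\pm(K,\alpha)|\le1,
\end{align*}
where $D_{K,\alpha}$ is an Euler product over $p\nmid d_K$ whose coefficients are bounded by the divisor function $\tau_4$. Its factor at an odd prime $p$ is
\begin{align}\label{factor}
1+\Bigg(\left(\frac{N\alpha}{p}\right)+\sum_{\fp\mid p,\ \deg\fp=1}\chi_\alpha(\fp)\Bigg)p^{-s}.
\end{align}
For $\alpha=1$ we have
\begin{align*}
D_{K,1}(s)=\left(1+a_K(2)(4^{-s}+2\cdot8^{-s})\right)\prod_{p>2}\left(1+a_K(p)p^{-s}\right).
\end{align*}
Here $a_K(p)=0$ if $p\mid d_K$, and otherwise $a_K(p)$ is one more than the number of degree one primes above $p$. Finally,
\begin{align*}
\left(\gamma^+(K,1),\gamma^-(K,1)\right)=\begin{cases}(1/8,\,1/2)&\text{if }d_K>0,\\(0,\,1/4)&\text{if }d_K<0.\end{cases}
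\end{align*}
\end{lemma}

\begin{proof}
Let $U=\prod_{v\mid\infty}K_v^\times\times\prod_\fp\mathcal O_\fp^\times$, and let $C_K$ be the idele class group. An element of $\Sel(K)$ is an element of $U$ times the square of an idele. This gives an exact sequence
\begin{align*}
\Sel(K)\to U/U^2\to C_K/C_K^2\to\Cl(K)/\Cl(K)^2\to1.
\end{align*}
So a character $\xi$ of $U/U^2$ comes from $h_2(K)$ characters $\varphi$ if it is trivial on $\Sel(K)$, and from none otherwise. In both cases the number is $2^{-r}\sum_\alpha\xi(\alpha)$.

Admissibility and $f(\varphi)$ depend only on $\xi$, one place of $\Q$ at a time. Hence for each $\alpha$ the sum over $\xi$ factors. We let $\gamma^\pm(K,\alpha)$ be $2^{-r}$ times the factor at infinity.

A set $S$ of odd total degree is either a single prime of degree one or the set of all primes above $p$. This gives \eqref{factor}. At $p=2$ there are the three choices $p^*=-4,\pm8$. At infinity, a totally real $K$ has one admissible choice for the sign $+$ and four for the sign $-$. A complex $K$ has none for $+$ and one for $-$.
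\end{proof}

We now attach an irreducible Artin representation $\pi_\alpha$ to each $\alpha\in\Sel(K)$. Let $\rho_K$ be the two-dimensional representation with $\zeta_K(s)=\zeta(s)L(s,\rho_K)$.
\begin{itemize}
\item For $\alpha=\pm1$, put $\pi_\alpha=\rho_K\otimes\chi_{N\alpha}$ and $e_\alpha=2$.
\item For $\alpha\ne\pm1$, put $\pi_\alpha=\textnormal{Ind}_K^\Q\chi_\alpha$ and $e_\alpha=1$.
\end{itemize}
In the second case $\alpha\cdot N\alpha$ is a nonsquare with square norm, so it defines a nonzero class in $H^1(\Q,V)$. Thus $\pi_\alpha$ is the twist by $\chi_{N\alpha}$ of an irreducible three-dimensional representation of $S_4$.

Every $\pi_\alpha$ is cuspidal automorphic. This is classical in the dihedral case, and in the $S_4$ case it follows from the theorems of Langlands-Tunnell [Tu] and Gelbart-Jacquet [GJ]. The conductor of $\pi_\alpha$ is at most $64|d_K|$. The projective image of $\pi_\alpha$ has a unique quotient $S_3$, so $\pi_\alpha$ determines $K$.

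Comparing Euler factors with \eqref{factor} gives
\begin{align}\label{factorization}
D_{K,\alpha}(s)=L(s,\chi_{N\alpha})^{e_\alpha}L(s,\pi_\alpha)B_{K,\alpha}(s).
\end{align}
Write $s=\sigma+it$. The Euler factors of $B_{K,\alpha}$ are polynomials in $p^{-s}$. They are $1+O(p^{-2\sigma})$ for $p\nmid2d_K$, and $1+O(p^{-\sigma})$ otherwise. So $B_{K,\alpha}$ is holomorphic for $\sigma>1/2$, and for $\sigma\ge3/4$ we have
\begin{align}\label{Bbound}
B_{K,\alpha}(s)\ll\exp\Big(O\Big(\sum_{p\mid d_K}p^{-\sigma}\Big)\Big)\ll_\varepsilon|d_K|^\varepsilon.
\end{align}
In this half plane the only possible pole of $D_{K,\alpha}$ is at $s=1$. It has order $2$ if $\alpha=1$, and order at most $1$ otherwise.

\begin{definition}
Let $\delta_0=10^{-11}$. A field $K\in\mathcal K$ is exceptional if some $L(s,\pi_\alpha)$ has a zero with $\sigma>1-\delta_0$ and $|t|\le|d_K|$. Otherwise it is regular.
\end{definition}

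\begin{lemma}\label{regular}
There are $O(T^{1/50})$ exceptional fields with $|d_K|\le T$. For each $\theta>0$ there is a $\delta_1>0$ such that, for every regular $K$ and every $\alpha\in\Sel(K)$,
\begin{align*}
|\log L(s,\pi_\alpha)|+\left|\frac{L'}{L}(s,\pi_\alpha)\right|\ll_\theta(\log|d_K|)^\theta\qquad(\sigma\ge1-\delta_1,\ |t|\le|d_K|/2).
\end{align*}
\end{lemma}

\begin{proof}
The first claim is Proposition \ref{inputs}(c) with $Q\ll T$, since $2\cdot10^7\cdot3^4\delta_0<1/50$.

For the second we use Littlewood's argument, with discs centered at $2+it$. The open disc of radius $1+\delta_0$ contains no zero, and on it $L(s,\pi_\alpha)\ll|d_K|^{O(1)}$ by convexity. The Borel-Carath\'eodory theorem gives $\log L\ll\log|d_K|$ on the disc of radius $1+\delta_0/2$. On the disc of radius $1-\eta$, the Euler product gives $\log L\ll_\eta1$. If $\eta$ is small in terms of $\theta$, the three circles theorem then gives $\log L\ll(\log|d_K|)^\theta$ on the disc of radius $1+\eta$. Cauchy's estimate bounds the derivative, with $\delta_1=\eta/2$.
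\end{proof}

Put $F_K(s)=D_{K,1}(s)\zeta(s)^{-2}=L(s,\rho_K)B_{K,1}(s)$.

\begin{lemma}\label{mean}
There is a $\delta_2>0$ such that
\begin{align*}
\sum_{\substack{K\textnormal{ regular}\\0<d_K\le T}}F_K(1)=\frac{\cP}{12}T+O(T^{1-\delta_2}),\qquad\sum_{\substack{K\textnormal{ regular}\\0<-d_K\le T}}F_K(1)=\frac{\cP}{4}T+O(T^{1-\delta_2}).
\end{align*}
\end{lemma}

\begin{proof}
Write $F_K(s)=\sum b_K(m)m^{-s}$. The Euler factors are polynomials with bounded coefficients, so $b_K(m)\ll m^\varepsilon$. Also, $b_K(m)$ depends only on the local conditions of Proposition \ref{inputs}(b) at the primes dividing $m$.

It suffices to treat the range $T<\pm d_K\le2T$. Let $R=T^\eta$ with $\eta>0$ small. We have
\begin{align*}
\sum_m\frac{b_K(m)}me^{-m/R}=\frac1{2\pi i}\int_{(1)}F_K(1+u)\Gamma(u)R^u\,du.
\end{align*}
Suppose $K$ is regular. Take $\delta_1$ from Lemma \ref{regular} with $\theta=1/2$, and move the line to $\text{Re}(u)=-\delta_1$. On this line $F_K(1+u)\ll T^\varepsilon$ for $|\text{Im}(u)|\le T/2$. The rest of the line is negligible, by convexity and the decay of $\Gamma$. So the sum equals $F_K(1)+O(T^\varepsilon R^{-\delta_1})$.

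For exceptional $K$ the sum is $O(T^\varepsilon)$. We may therefore include these fields at a cost of $O(T^{1/50+\varepsilon})$. Proposition \ref{inputs}(b) now gives
\begin{align*}
\sum_{T<\pm d_K\le2T}\ \sum_m\frac{b_K(m)}me^{-m/R}=\kappa^\pm T\sum_m\frac{\bar b(m)}me^{-m/R}+O(R^{A+1}T^{1-\delta}),
\end{align*}
where the multiplicative function $\bar b$ is the mean of $b_K$ under the measures $\mu_p$.

Given that $p$ is unramified, $a_K(p)$ has mean $2$. Hence $\bar b(p)=O(1/p)$, and $\sum|\bar b(m)|m^{-3/4}$ converges. Up to $O(R^{-1/4})$, the last sum over $m$ therefore equals
\begin{align*}
\prod_p\left(1+\frac p{p+1}\cdot\frac2p\right)\left(1-\frac1p\right)^2=\frac{\pi^2}6\cP.
\end{align*}
Multiplying by $\kappa^\pm$ and choosing $\eta<\delta/(A+1)$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small $\theta>0$, and put $\cL=\log X$ and $Y=\exp(\cL^{2\theta})$.

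The indicator function of $[0,1]$ lies between two smooth functions $W:[0,\infty)\to[0,1]$, each equal to $1$ on $[0,1-1/\cL]$ and to $0$ beyond $1+1/\cL$, with $W^{(j)}\ll_j\cL^j$. Their Mellin transforms satisfy $\widehat W(1)=1+O(1/\cL)$ and $\widehat W'(1)\ll1$, and
\begin{align*}
\widehat W(s)\ll_j|s|^{-1}(\cL/|s|)^j\qquad(1/2\le\sigma\le2,\ j\ge0).
\end{align*}
By Lemmas \ref{param} and \ref{series}, it is enough to evaluate, for each such $W$, the sum
\begin{align*}
\sum_{|d_K|\le2X}\ \sum_{\alpha\in\Sel(K)}\gamma^\pm(K,\alpha)J_{K,\alpha},\qquad J_{K,\alpha}=\frac1{2\pi i}\int_{(2)}D_{K,\alpha}(s)\widehat W(s)x_K^s\,ds,
\end{align*}
where $x_K=X/|d_K|$.

The bound on the coefficients of $D_{K,\alpha}$ gives
\begin{align}\label{trivial}
J_{K,\alpha}\ll x_K\log^3(2+x_K).
\end{align}
Since $d_K$ has $O(\cL)$ prime factors, the first estimate in \eqref{Bbound} gives $B_{K,\alpha}(s)\ll\cL^\theta$ for $\sigma\ge1-\cL^{-\theta}$. We divide the fields into four classes.

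\medskip
\emph{Large fields, $|d_K|>X/Y$.} By \eqref{trivial} and Proposition \ref{inputs}(a), these contribute $O(X(\log Y)^4)=O(X\cL^{8\theta})$.

\medskip
\emph{Small fields, $|d_K|\le Y$.} Move the line to $\sigma=3/4$. By convexity the new integral is $\ll x_K^{3/4}(Y\cL)^{O(1)}\ll x_K$. Convexity also gives $L(s,\pi_\alpha)\ll(\log Y)^3$ on the disc $|s-1|\le1/\log Y$. So $(s-1)^2D_{K,\alpha}(s)\ll\cL^{7\theta}$ on this disc, and the residue at $s=1$ is $O(x_K\cL^{1+7\theta})$. By Proposition \ref{inputs}(a), these fields contribute $O(X\cL^{1+9\theta})$.

\medskip
\emph{Exceptional fields with $Y<|d_K|\le X/Y$.} The trivial bound on class numbers gives $\#\Sel(K)\ll|d_K|^{1/2+\varepsilon}$. By \eqref{trivial} and Lemma \ref{regular}, these fields contribute $O(X\cL^3Y^{-1/3})=O(X)$.

\medskip
\emph{Regular fields with $Y<|d_K|\le X/Y$.} On the line $\sigma=1+\cL^{-\theta}$, the Euler product gives $L(s,\pi_\alpha)\ll\cL^{3\theta}$. Integrating the bound for $L'/L$ in Lemma \ref{regular} extends this estimate to the region $\sigma\ge1-\cL^{-\theta}$, $|t|\le\cL^2$.

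Start from the line $\sigma=1+1/\cL$, and move the segment $|t|\le\cL^2$ to $\sigma=1-\cL^{-\theta}$. On the whole contour $D_{K,\alpha}(s)\ll\cL^{O(1)}$. The tails and the horizontal segments contribute $O(x_K)$, by the decay of $\widehat W$. The shifted segment contributes $O(x_K)$ as well, because $x_K\ge Y$ gives $|x_K^s|\le x_K\exp(-\cL^\theta)$ there.

It remains to take the residue at $s=1$. By \eqref{factorization} it is $O(x_K\cL^{4\theta})$ for $\alpha\ne1$. For $\alpha=1$, Cauchy's estimate gives $F_K'(1)\ll\cL^{5\theta}$, so the residue is
\begin{align*}
\widehat W(1)F_K(1)\,x_K\log x_K+O(x_K\cL^{5\theta}).
\end{align*}
By Proposition \ref{inputs}(a), the error terms from this class total $O(X\cL^{1+5\theta})$.

\medskip
We sum the main terms by Lemma \ref{mean} and partial summation, using
\begin{align*}
\int_Y^{X/Y}\log\left(\frac Xu\right)\frac{du}u=\frac12\cL^2+O(\cL^{1+2\theta}).
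\end{align*}
With the values of $\gamma^\pm(K,1)$ from Lemma \ref{series}, the coefficient of $\cP X\cL^2$ is
\begin{align*}
\frac12\cdot\frac18\cdot\frac1{12}=\frac1{192}\quad\text{for the sign }+,\qquad\frac12\left(\frac12\cdot\frac1{12}+\frac14\cdot\frac14\right)=\frac{10}{192}\quad\text{for the sign }-.
\end{align*}
The total error is $O(X\cL^{1+9\theta})$, and $\theta$ is arbitrarily small.
\end{proof}

\begin{corollary}
The average number of unramified $S_4$-extensions, Galois over $\Q$, of a real quadratic field with $d_k\le X$ is asymptotic to $\frac{\pi^2}{576}\cP(\log X)^2$. For imaginary quadratic fields the constant is ten times as large.
\end{corollary}

\section{Bibliography}

\begin{description}
\item[{[A]}] B. Alberts: ``Cohen-Lenstra Moments for Some Nonabelian Groups''. arXiv preprint, 2016.
\item[{[AK]}] B. Alberts and J. Klys: ``The distribution of $H_8$-extensions of quadratic fields''. Int. Math. Res. Not., 2021.
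\item[{[AO]}] B. Alberts and E. O'Dorney: ``Harmonic analysis and statistics of the first Galois cohomology group''. Res. Math. Sci. 8, 2021.
\item[{[Bh]}] M. Bhargava: ``The geometric sieve and the density of squarefree values of invariant polynomials''. arXiv:1402.0031, 2014.
\item[{[Bh2]}] M. Bhargava: ``The density of discriminants of quartic rings and fields''. Ann. of Math. 162, 2005.
\item[{[BTT]}] M. Bhargava, T. Taniguchi and F. Thorne: ``Improved error estimates for the Davenport-Heilbronn theorems''. Math. Ann. 389, 2024.
\item[{[CK]}] P. J. Cho and H. H. Kim: ``Central limit theorem for Artin $L$-functions''. Int. J. Number Theory 13, 2017.
\item[{[CKPS]}] S. Chan, P. Koymans, C. Pagano and E. Sofos: ``Averages of multiplicative functions along equidistributed sequences''. J. Number Theory, 2025.
\item[{[CL]}] H. Cohen and H. W. Lenstra, Jr.: ``Heuristics on class groups of number fields''. Lecture Notes in Math. 1068, Springer, 1984.
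\item[{[CT]}] H. Cohen and F. Thorne: ``Dirichlet series associated to quartic fields with given cubic resolvent''. Res. Number Theory 2, 2016.
\item[{[DH]}] H. Davenport and H. Heilbronn: ``On the density of discriminants of cubic fields. II''. Proc. Roy. Soc. London Ser. A 322, 1971.
\item[{[GJ]}] S. Gelbart and H. Jacquet: ``A relation between automorphic representations of $\GL(2)$ and $\GL(3)$''. Ann. Sci. \'Ecole Norm. Sup. 11, 1978.
\item[{[Kl]}] J. Klys: ``Moments of unramified 2-group extensions of quadratic fields''. arXiv preprint, 2017.
\item[{[KLST]}] P. Koymans, R. J. Lemke Oliver, E. Sofos and F. Thorne: ``Asymptotics for 6-torsion and $D_6$-extensions''. arXiv:2512.21920, 2025.
\item[{[KPS]}] P. Koymans, C. Pagano and E. Sofos: ``Elliptic fibrations and $3\cdot2^k$''. arXiv preprint, 2024.
\item[{[LL]}] A. Landesman and I. Levy: ``Homological stability for Hurwitz spaces and applications''. arXiv preprint, 2025.
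\item[{[PTW]}] L. B. Pierce, C. L. Turnage-Butterbaugh and M. M. Wood: ``An effective Chebotarev density theorem for families of number fields, with an application to $\ell$-torsion in class groups''. Invent. Math. 219, 2020.
\item[{[Se]}] J.-P. Serre: ``L'invariant de Witt de la forme $\textnormal{Tr}(x^2)$''. Comment. Math. Helv. 59, 1984.
\item[{[Sh]}] P. Shiu: ``A Brun-Titchmarsh theorem for multiplicative functions''. J. Reine Angew. Math. 313, 1980.
\item[{[SST]}] A. Shankar, A. S\"odergren and N. Templier: ``Sato-Tate equidistribution of certain families of Artin $L$-functions''. Forum Math. Sigma 7, 2019.
\item[{[Tu]}] J. Tunnell: ``Artin's conjecture for representations of octahedral type''. Bull. Amer. Math. Soc. 5, 1981.
\item[{[TZ]}] J. Thorner and A. Zaman: ``An unconditional $\GL_n$ large sieve''. Adv. Math. 378, 2021; arXiv:1906.07717.
\item[{[W]}] M. M. Wood: ``Nonabelian Cohen-Lenstra moments''. Duke Math. J. 168, 2019.
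\end{description}

\end{document}
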